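# Finiteness properties of solvable groups of finite rank and of S-arithmetic groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, for every $n$, which solvable groups of finite rank and which $S$-arithmetic groups over number fields are of type $F_n$. The answer is a finite condition on the weights of $p$-adic Lie algebra homology. It extends Abels' criterion for finite presentability and Åberg's criterion for metabelian groups.

## 1. Introduction

A group is of type $F_n$ if it has a classifying space with finite $n$-skeleton. It is of type $FP_n$ over a ring (by default $\mathbb Z$) if the trivial module has a projective resolution that is finitely generated through degree $n$. For $n\ge2$, type $F_n$ means $FP_n$ and finitely presented.

### Previous results

- Reductive $S$-arithmetic groups over number fields are $F_\infty$ (Borel–Serre [BS]). For general algebraic groups, Kneser [Kn] ($n\le 2$) and Tiemeyer [Ti] (all $n$) reduced type $F_n$ to a problem about $p$-adic groups.
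- Abels [Ab] solved that problem for $n=2$. Cornulier and Tessera [CT] extended his theorem to products of local fields.
- Åberg [Å] proved that a metabelian group of finite rank is $FP_n$ exactly when it is $n$-tame. He also showed that tameness is necessary for solvable groups of finite rank. Kochloukova, Martínez-Pérez and Nucinkis [KMN, §5] conjectured a sufficient condition.
- For $n\ge3$, particular non-metabelian families were treated by Abels–Brown [AB], Witzel [Wi] and Schesler [Sc]. Schesler handles subgroups of Borel groups of classical type when the inverted primes are large.

To my knowledge, no general criterion was known for any finite $n\ge3$. We give one for every $n$.

### The criterion

Let $E=\mathbb R^d$. A *graded algebra* is a finite sum $\mathfrak u=\bigoplus_{p\in S}\mathfrak u_p$. Each $\mathfrak u_p=\bigoplus_\alpha\mathfrak u_{p,\alpha}$ is a finite-dimensional nilpotent Lie algebra over $\mathbb Q_p$, graded by rational linear forms $\alpha\in E^*$ called *weights*. For $j\ge 1$, let $W_j$ be the set of weights of
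$$H_j(\mathfrak u):=\bigoplus_pH_j(\mathfrak u_p;\mathbb Q_p).$$
Consider the following condition.

> $(*_n)$ For $1\le j\le n$ and $\lambda\in W_j$, the form $-\lambda$ is not a nonnegative linear combination of at most $n-j$ elements of $W_1$.

The empty combination is $0$. We call $\mathfrak u$ *$n$-tame* if this holds for $j=1$.

Let $\Gamma_1$ be a finitely generated virtually solvable group of finite Prüfer rank. It is minimax [LR]. By [KL, Theorem 1.5], it is a quotient of a finitely generated, virtually torsion-free, virtually solvable minimax group, with kernel in the Fitting subgroup. So $\Gamma_1$ has a finite-index subgroup $\Gamma/R$, where
$$R\le N\lhd\Gamma,\qquad N\text{ is torsion-free nilpotent minimax},\qquad \Gamma/N=\mathbb Z^d.\tag{1}$$
If $\Gamma_1$ is virtually torsion-free, one can take $R=1$.

Let $\mathfrak n$ be the rational Mal'cev Lie algebra of $N$. For $M\le N$, let $\mathfrak d_p(M)$ be the largest $\mathbb Q_p$-subspace of the $\mathbb Z_p$-span of $\log M$ in $\mathfrak n_p=\mathfrak n\otimes\mathbb Q_p$. Put
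$$\mathfrak u_p=\mathfrak d_p(N)/\mathfrak d_p(R).$$
The composition factors of the $\Gamma$-module $H_j(\mathfrak u_p)\otimes\overline{\mathbb Q}_p$ are characters $\chi$ of $\mathbb Z^d$. Let $W_j$ consist of the forms $\log_p|\chi|_p$, for all $p$. We show in §7 that these sets come from a grading of $\mathfrak u$.

**Theorem A.** *For $n\ge1$, the following are equivalent: $\Gamma_1$ is of type $F_n$; $\Gamma_1$ is of type $FP_n$; $(*_n)$ holds. Over any field, $\Gamma_1$ is of type $FP_n$ if and only if $\mathfrak u$ is $n$-tame. The same statements hold for every group $\Gamma/R$ as in (1).*

Now let $\mathbf G$ be any linear algebraic group over a number field $F$. For a place $v\mid p$, choose a maximal connected $F_v$-split solvable subgroup $\mathbf U_v\rtimes\mathbf T_v$. Regard $\mathfrak u_v=\operatorname{Lie}\mathbf U_v(F_v)$ as a Lie algebra **over $\mathbb Q_p$**, graded by the characters of $\mathbf T_v$.

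**Theorem B.** *An $S$-arithmetic subgroup of $\mathbf G$ is of type $F_n$ if and only if it is of type $FP_n$, if and only if $\mathfrak u_v$ satisfies $(*_n)$ for every finite place $v\in S$.*

For $n=2$ this is Abels' criterion. For $n\geq3$, it is not enough to require $n$-tameness and $0\notin W_j$ for $j\le n$ (Example 8.3). In §8 we also prove the conjectures of [KMN] for groups of finite rank, and remove the restrictions in Schesler's finiteness theorem.

### Method

We start from an idea of Lorensen [Lo]. He studies the homology of a nilpotent normal subgroup as a module over an abelian quotient. Pontryagin duality turns Černikov modules into $p$-adic lattices, and lattices with no common constituent interact only through bounded torsion. We apply this to the relative homology of a $p$-adic unipotent group and its compact open subgroups (§4 and §6).

The main additional ingredient is an annihilation theorem (§3). It shows that this relative homology detects every obstruction. The complexes we use are coset complexes in the sense of Abels–Holz [AH].

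## 2. Complexes and sheaves

### Direct systems

A direct system $(M_r)$ is *null* if for every $r$ some map $M_r\to M_{r'}$ is zero. Null systems form a Serre class, and $\approx$ denotes isomorphism modulo this class. We often omit $r$. The universal coefficient spectral sequence gives the following.

**Lemma 2.1.** *Let $C$ be a system of nonnegative complexes of free $\mathbb ZP$-modules, with $H_i(C)$ null for $i<m$. For any $P$-module $B$, the system $H_i(C\otimes_PB)$ is null for $i<m$, and $H_m(C\otimes_PB)\approx H_m(C)\otimes_PB$. The same holds over a field.*

### The complexes $\Delta_r$

Fix a graded algebra $\mathfrak u$ and put $U=\exp\mathfrak u$. Choose $e$ so that all weights map $\mathbb Z^d$ into $\frac1e\mathbb Z$.

A *gauge* consists of ultrametric norms on the spaces $\mathfrak u_{p,\alpha}$, with nonzero values in $p^{\mathbb Z/e}$, such that $\|[x,y]\|\le p^{-2}\|x\|\|y\|$ for homogeneous $x,y\in\mathfrak u_p$. For $q\in E$ put
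$$\mathfrak k_q=\bigoplus_{p,\alpha}\{x\in\mathfrak u_{p,\alpha}:\|x\|<p^{\alpha(q)}\},\qquad K_q=\exp\mathfrak k_q .$$
The $p$-parts of $\mathfrak k_q$ are powerful Lie lattices, so $K_q$ is a compact open subgroup [DDMS, Ch. 9]. In a graded quotient of $\mathfrak u$, the quotient norms form a gauge whose groups are the images of the $K_q$.

Start from any norms with nonzero values in $p^{\mathbb Z/e}$, and define
$$\|x\|_r=\inf\Big\{\max_i p^{-(2i-1)r}\|x_i\| : x=\sum_i x_i,\ x_i\in\gamma_i\mathfrak u\cap\mathfrak u_{p,\alpha}\Big\}.\tag{2}$$
Here $\gamma_i$ is the lower central series. The bracket has norm $O(p^{-r})$, so these are gauges for large $r$. We consider only such $r$. For each $q$, the groups $K^r_q$ increase and exhaust $U$.

The hyperplanes $\alpha(q)\in\frac1e\mathbb Z$ (for $\alpha\ne0$) and $q_i\in\mathbb Z$ cut $E$ into bounded cells. There are finitely many cells modulo $e\mathbb Z^d$, and the sequence $(K_q^r)_r$ depends only on the open cell containing $q$. For $v\in e\mathbb Z^d$, multiplication by $p^{-\alpha(v)}$ on $\mathfrak u_{p,\alpha}$ is an automorphism $\delta_v$, and
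$$\delta_v(K_q^r)=K^r_{q+v}.\tag{3}$$

Let $EU$ be the contractible simplicial set of all tuples $\tau=(g_0,\dots,g_k)$ in $U$. For a given gauge, the set
$$\Omega_\tau=\{q\in E: g_0^{-1}g_i\in K_q\text{ for all }i\}$$
is open and convex. Let $\Delta\subset EU$ consist of the tuples with $\Omega_\tau\neq\emptyset$. The gauges (2) give an exhaustion $(\Delta_r)$ of $EU$. Different initial norms give mutually cofinal exhaustions.

**Theorem 2.2.** *The systems $\tilde H_i(\Delta_r;\mathbb Z)$ are null for all $i<n$ if and only if $(*_n)$ holds. With coefficients in a field, they are null for all $i<n$ if and only if $\mathfrak u$ is $n$-tame.*

We prove this in §§3–6. Write $\bar C=C(EU)/C(\Delta)$ for the relative chain complex. It consists of free $\mathbb ZU$-modules, and $H_m(\bar C)=\tilde H_{m-1}(\Delta)$.

### Sheaves

For a sheaf on $E$, or a nonnegative chain complex of sheaves, put
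$$H_k(\mathcal F)=H_c^{d-k}(E;\mathcal F).$$
This commutes with sums and filtered colimits. For a complex with homology sheaves $\mathcal H_b$, there is a spectral sequence $H_a(\mathcal H_b)\Rightarrow H_{a+b}(\mathcal F)$. We write $\mathcal F_Z$ for restriction to an open or closed set $Z$, extended by zero.

Define $\mathcal C_k=\bigoplus_{\tau\in U^{k+1}}\mathbb Z_{\Omega_\tau}$, with the simplicial differential. The stalk of $\mathcal C$ at $q$ is the sum of the chain complexes of the full simplices on the cosets $gK_q$. Thus $\mathcal C$ resolves a sheaf $\mathcal M=\mathcal M(U)$ with stalks $\mathbb Z[U/K_q]$.

Let $A$ be $\mathbb Q_p$ with a rescaled absolute value. Put $A(t)=\{a:\|a\|<p^t\}$ and $A(\infty)=A$. A *coefficient sheaf of weight $\lambda$* is the quotient $\mathcal A$ of the constant sheaf $A$ with stalks $A/A(\lambda(q))$. We also allow any constant sheaf as a coefficient sheaf of weight $0$.

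**Lemma 2.3.** *Let $\mathcal A$ be a coefficient sheaf of weight $\lambda$.*

(a) *If $\Omega\ne\emptyset$ is open and convex, then $H_*(\mathcal A_\Omega)$ is concentrated in degree $0$. There it equals $A/A(\sup_\Omega\lambda)$, or the stalk if $\mathcal A$ is constant.*

(b) *If $\Pi=\{q:\alpha_i(q)\le s_i\text{ for all }i\}$ is a polyhedron, then $H_k(\mathcal A_\Pi)=0$ for $k\ne\dim\operatorname{span}(\lambda,\alpha_1,\alpha_2,\dots)$.*

(c) *Suppose in (b) that $\alpha_1,\dots,\alpha_k$ are linearly independent and $-\lambda=\sum t_i\alpha_i$ with all $t_i>0$. Then $H_k(\mathcal A_\Pi)=A/A(\min_\Pi\lambda)$.*

*Proof.* (a) The constant case is standard. Otherwise, integration along the fibres of $\lambda$ reduces us to an open interval in $\mathbb R$. A section that is nonzero at $t$ is nonzero just to the left of $t$, so $H^0_c=0$. The kernel of $A\to\mathcal A$ is the image of $\bigoplus_{a\neq 0}\mathbb Z_{(\log_p\|a\|,\infty)}$. Right exactness of $H_c^1$ gives the formula.

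(b) Dividing $E$ by the common kernel of the forms does not change $H_k$. So assume that they span $E^*$. We must show that $H_c^i(\Pi;\mathcal A)=0$ for $i>0$.

A nonempty polyhedron containing no line is either compact and contractible, or homeomorphic to a closed half-space. In the second case its compactly supported cohomology vanishes. This settles $\lambda=0$.

If $\lambda\ne0$, the nonempty fibres of $\lambda|_\Pi$ contain no line and have a common recession cone. If they are unbounded, all cohomology vanishes. Otherwise $\lambda|_\Pi$ is proper with contractible fibres, and we obtain $H_c^*(\lambda(\Pi);\mathcal A)$. On this closed interval, $\mathcal A$ is a quotient of a sum of sheaves $\mathbb Z_J$, with each $J$ a closed interval bounded above. Hence $H^1_c=0$.

(c) The case $k=0$ is clear. Otherwise the fibres above are compact and $\lambda(\Pi)=[s,\infty)$. Sections over this interval have compact support and correspond bijectively to their germs at $s$. ∎

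By (a), $H_*(\mathcal M\otimes\mathcal A)$ is the homology of the complex
$$C(\Delta;\mathcal A)=\bigoplus_{\tau\in\Delta}A/A(\sup\nolimits_{\Omega_\tau}\lambda).\tag{4}$$
For constant $\mathcal A$ this means the ordinary chain complex. In particular $H_*(\mathcal M)=H_*(\Delta)$.

## 3. The annihilation theorem

A *letter of weight $\alpha$* is an element $x-1\in\mathbb ZU$ with $x\in\exp\mathfrak u_{p,\alpha}$. A *word* is a product of letters. Words, including the empty word, span $\mathbb ZU$.

**Theorem 3.1.** *Fix a gauge and a coefficient sheaf $\mathcal A$. If the weights of the letters of a word span a space of dimension greater than $k$, then the word annihilates $H_k(\mathcal M\otimes\mathcal A)$.*

*Proof.* For a subspace $L\subset E^*$, let $U_L=\exp\bigoplus_{p}\bigoplus_{\alpha\in L}\mathfrak u_{p,\alpha}$. Let $\lambda$ be the weight of $\mathcal A$. For a tuple $\tau$, let $L(\tau)$ be the smallest subspace $L\ni\lambda$ such that $\tau$ lies in $U_L$.

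*Step 1: every class of degree $k$ is represented in (4) by tuples with $\dim L(\tau)\le k$.*

Choose a homogeneous basis $b_1,\dots,b_h$, with $b_i\in\mathfrak u_{p_i,\alpha_i}$, whose tails $\mathfrak u^i=\langle b_i,\dots,b_h\rangle$ form a central series. Every $g\in U$ is uniquely of the form $\exp(t_1b_1)\cdots\exp(t_hb_h)$. It lies in $U_L$ exactly when $t_i=0$ for all $\alpha_i\notin L$. Well-order each $\mathbb Q_p$ with $0$ first, and order $U$ lexicographically.

The image of $\mathfrak k_q\cap\mathfrak u^i$ in $\mathfrak u^i/\mathfrak u^{i+1}$ is a ball $B_i(q)=\{t:c_i|t|<p_i^{\alpha_i(q)}\}$. Among the elements of $gK_q$ sharing the first $i-1$ coordinates of $g$, the $i$-th coordinate ranges over $t_i+B_i(q)$. So $g$ is least in $gK_q$ if and only if each $t_i$ is least in $t_i+B_i(q)$. The set $\Pi_g$ of such $q$ is either empty or of the form
$$\{q:\alpha_i(q)\le s_i\text{ for all $i$ with }t_i\ne0\}.$$

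Since $\mathfrak k_q$ is graded, any possible decrease of $t_i$ can be achieved by right multiplication by an element of $K_q\cap\exp\mathfrak u_{p_i,\alpha_i}$. Only nonzero coordinates can be decreased. Hence *if a coset meets $U_L$, its least element lies in $U_L$.*

Let $\mathcal C^{\le k}\subset\mathcal C$ be spanned by the tuples with $\dim L(\tau)\le k$. In each coset, these tuples are closed under prepending the least element, so they form a cone or the empty set. Thus $\mathcal C^{\le k}$ resolves the subsheaf $\mathcal M^{\le k}$ generated by the elements $g$ with $\dim L(g)\le k$.

The well-ordering filters $\mathcal M/\mathcal M^{\le k}$ with factors $\mathbb Z_{\Pi_g}$, where $\dim L(g)>k$. All stalks are free, so tensoring with $\mathcal A$ preserves these exact sequences. Lemma 2.3(b) and transfinite induction give $H_k((\mathcal M/\mathcal M^{\le k})\otimes\mathcal A)=0$. This proves Step 1.

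*Step 2: the action of a letter $x-1$ of weight $\alpha$.*

Suppose $\tau=(g_0,\dots,g_m)\in\Delta$ and $\alpha\notin L=L(\tau)$. Choose $w\in E$ annihilated by $L$, with $\alpha(w)=1$. For $q\in\Omega_\tau$, the points $q+tw$ stay in $\Omega_\tau$ and have the same value of $\lambda$.

All weights occurring in $\log(g_0^{-1}xg_0)$ lie in $\alpha+L$. So $g_0^{-1}xg_0\in K_{q+tw}$ for large $t$, and then all $g_i$ and $xg_i$ lie in one coset of $K_{q+tw}$. Consequently each tuple in
$$h_x(\tau)=\sum_i(-1)^i(g_0,\dots,g_i,xg_i,\dots,xg_m)$$
belongs to $\Delta$, and its value of $\sup\lambda$ is at least that of $\tau$. Put $h_x(\tau)=0$ when $\alpha\in L(\tau)$. Then $h_x$ is a well-defined operator on (4).

The chain map $\varphi_x=x-1-\partial h_x-h_x\partial$ induces $x-1$ on homology. Let $L\ni\lambda$ be any subspace. If $\alpha\in L$, then $\varphi_x$ preserves the chains in $U_L$. If $\alpha\notin L$, then $\varphi_x$ kills them, by the prism identity.

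When $\dim L\le k$, some letter of our word has weight outside $L$. So the corresponding product of the maps $\varphi_x$ kills all chains in $U_L$. Step 1 finishes the proof. ∎

## 4. Relative homology

Group homology is that of abstract groups.

**Lemma 4.1.** *Let $P=\exp\mathfrak a$ for a graded algebra $\mathfrak a$, and let $K=\prod K_p$ be a compact open subgroup. For $j\ge1$ there is an exact sequence*
$$0\to H_j(\mathfrak a)/\Lambda(K)\to H_j(P,K;\mathbb Z)\to\Phi(K)\to0,$$
*with $\Lambda(K)$ compact open and $\Phi(K)$ finite. It is natural for inclusions of such subgroups and for continuous automorphisms of $P$.*

*Proof.* The inclusion $K\to P$ is the rationalization of a nilpotent group, so $\tilde H_*(P)=\tilde H_*(K)\otimes\mathbb Q$ [HMR]. Therefore
$$H_j(P,K;\mathbb Z)\cong H_{j+1}(P,K;\mathbb Q/\mathbb Z)\cong H_j(K;\mathbb Q/\mathbb Z)\cong\bigoplus_pH_j(K_p;\mathbb Q_p/\mathbb Z_p).$$
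The last step uses that $K_p$ is uniquely divisible by all other primes.

The abstract and continuous cohomology groups of $K_p$ with coefficients $\mathbb Z/p^s$ agree and are finite. This holds for $\mathbb Z_p$, and follows in general by induction along a central series with factors $\mathbb Z_p$. Thus the $p$-summand above is the Pontryagin dual of the finitely generated $\mathbb Z_p$-module $H^j_{\rm cts}(K_p;\mathbb Z_p)$.

Lazard's theorem [La, V.2.4] gives a natural isomorphism
$$H^j_{\rm cts}(K_p;\mathbb Z_p)\otimes\mathbb Q\cong H^j(\mathfrak a_p)^{K_p}=H^j(\mathfrak a_p).$$
So $H^j_{\rm cts}(K_p;\mathbb Z_p)$ has a finite torsion subgroup, with quotient a lattice in $H^j(\mathfrak a_p)$. Dualizing gives the sequence. ∎

Let $\mathfrak a\subset\mathfrak u$ be a graded ideal, $P=\exp\mathfrak a$, and $\bar U=U/P$. Define $\Delta'\supset\Delta$ and $\mathcal C'\supset\mathcal C$ using the groups $PK_q$ in place of $K_q$. Then $\mathcal C'$ resolves $\mathcal M(\bar U)$. Let $\mathcal D=(\mathcal C'/\mathcal C)_P$ be the complex of coinvariants. Since $P$ acts freely on tuples, Lemma 2.3(a) gives
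$$H_*(\mathcal D)=H_*\big((C(\Delta')/C(\Delta))_P\big).\tag{5}$$
Decomposing into cosets shows that the homology sheaves $\mathcal H_j$ of $\mathcal D$ have stalks
$$(\mathcal H_j)_q=\mathbb Z\bar U\otimes_{\bar K_q}H_j(P,P\cap K_q).$$
The maps between nearby stalks are induced by inclusion. In particular $\mathcal H_0=0$.

For a weight $\mu$ of $H_j(\mathfrak a_p)$, let $\mathcal A_r(\mu)$ be the coefficient sheaf of weight $\mu$ defined by the norm $p^{-r}|\cdot|$.

**Proposition 4.2.** *For $j\geq 1$, the system $\mathcal H_j$ has a finite $U$-invariant filtration. One factor is null. The others are $\approx\mathcal M_r(\bar U)\otimes\mathcal A_r(\mu)$, where $\mu$ runs through the weights of $H_j(\mathfrak a)$ with multiplicity. With field coefficients, every $\mathcal H_j$ is null.*

*Proof.* Apply Lemma 4.1 to each stalk. For fixed $q$ we have $\varinjlim_r H_j(P,P\cap K_q^r)=0$. Hence the finite groups $\Phi(P\cap K_q^r)$ form a null system, and the lattices $\Lambda_q^r=\Lambda(P\cap K_q^r)$ exhaust $H_j(\mathfrak a)$. By (3) only finitely many $q$ need be considered, so the quotient sheaves coming from $\Phi$ form a null system.

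Over a field the relative homology groups are finite-dimensional, by Lemma 4.1 and universal coefficients. The same argument then proves the last assertion.

The remaining subsheaf has stalks $\mathbb Z\bar U\otimes_{\bar K_q}(H_j(\mathfrak a)/\Lambda_q^r)$. Choose a graded $\bar U$-invariant flag in $H_j(\mathfrak a)$ with one-dimensional trivial factors. A factor $\mathbb Q_p$ of weight $\mu$ contributes a sheaf with stalks
$$\mathbb Z[\bar U/\bar K_q^r]\otimes(\mathbb Q_p/B_q^r),$$
where $B_q^r$ is the lattice induced by $\Lambda^r_q$.

These lattices exhaust $\mathbb Q_p$ as $r$ grows, and $B^r_{q+v}=p^{-\mu(v)}B^r_q$ by (3). So they are mutually cofinal with the balls $\{|a|<p^{\mu(q)+r}\}$, uniformly in $q$. This gives the stated equivalence. ∎

## 5. Sufficiency in Theorem 2.2

Let $\mathcal L$ be the finite set of subspaces of $E^*$ spanned by weights of $\mathfrak u$, including $0$. For $L\in\mathcal L$, let $\mathfrak a_L$ be the ideal generated by all $\mathfrak u_{p,\alpha}$ with $\alpha\notin L$. Put $P_L=\exp\mathfrak a_L$ and
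$$I_L=\ker(\mathbb ZU\to\mathbb Z[U/P_L]).$$
The ideal $I_L$ is spanned by the words containing a letter of weight outside $L$.

Let $\sigma_L$ be the cone of nonnegative combinations of $W_1\cap L$. A graded nilpotent Lie algebra is generated by homogeneous lifts of its abelianization. Hence every weight of $\mathfrak u/\mathfrak a_L$ is a nonempty sum of elements of $W_1\cap L$.

**Lemma 5.1.** *Assume $(*_n)$, and let $l=\dim L<n$. Then some $w\in E$ is positive on all weights of $\mathfrak u/\mathfrak a_L$; this needs only $n$-tameness. If $\mu$ is a weight of $H_j(\mathfrak a_L)$ with $1\le j\le n-l$, we can also arrange $\mu(w)>0$.*

*Proof.* By Carathéodory's theorem, each element of $\sigma_L$ is a nonnegative combination of at most $l$ elements of $W_1$. Hence $W_j\cap(-\sigma_L)=\emptyset$ for $1\le j\le n-l$. The case $j=1$ shows that $W_1\cap L$ has no nontrivial nonnegative relation. Separation gives the first assertion. For the second, it likewise suffices to prove $\mu\notin-\sigma_L$.

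The set $Z=E^*\setminus(-\sigma_L)$ is stable under adding elements of $\sigma_L$. It contains every nonempty sum of elements of $W_1\cap L$. Work at one prime, put $\bar{\mathfrak u}=\mathfrak u/\mathfrak a_L$, and induct on $j$.

By the Hochschild–Serre spectral sequence, a weight of $H_0(\bar{\mathfrak u};H_j(\mathfrak a_L))$ either lies in $W_j$ or is a weight of $H_i(\bar{\mathfrak u};H_{j+1-i}(\mathfrak a_L))$ for some $i\ge2$. In both cases it lies in $Z$. Since $\bar{\mathfrak u}$ acts nilpotently, every weight of $H_j(\mathfrak a_L)$ is such a weight plus an element of $\sigma_L$. ∎

Assume $(*_n)$. We prove by induction on $m\le n$ that $M=H_m(\bar C)$ is null. The case $m=0$ is trivial. We use one observation repeatedly: if $M/IM$ and $M/JM$ are null, then so is $M/IJM$, as one sees by composing two transition maps.

**Claim.** *$M/I_LM$ is null for every $L\in\mathcal L$ with $l=\dim L<m$.*

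We induct on $l$, applying §4 with $P=P_L$. By Lemma 5.1, every finite subset of $\bar U$ lies in $\bar K_{tw}$ for large $t$. So $\Delta'=EU$. Lemma 2.1 and (5) give
$$M/I_LM\approx H_m(\bar C_P)=H_m(\mathcal D).$$
By Proposition 4.2, modulo null systems this has a finite filtration whose factors are subquotients of the systems
$$H_k\big(\mathcal M_r(\bar U)\otimes\mathcal A_r(\mu)\big),\qquad k+j=m,\quad j\ge1,\tag{6}$$
where $\mu$ is a weight of $H_j(\mathfrak a_L)$.

Suppose $k\ge l$. Then $j\le n-l$, so Lemma 5.1 gives $w$ that is positive on $\mu$ and on all weights of $\bar{\mathfrak u}$. For every tuple $\tau$ in $\bar U$, the set $\Omega_\tau$ contains $tw$ for large $t$. Hence $\sup_{\Omega_\tau}\mu=\infty$ and the complex (4) is zero. So (6) vanishes.

Suppose $k<l$. Let $J$ be the product, in any order, of the ideals $I_{L'}$ with $L'\in\mathcal L$ and $L'\subsetneq L$. It is spanned by words that have a letter outside each such $L'$. Such a word either has a letter outside $L$, and so is zero in $\mathbb Z\bar U$, or has weights spanning $L$. By Theorem 3.1, $J$ annihilates (6).

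If $l=0$, only the first case occurs and we are done. Otherwise $J^s(M/I_LM)$ is null for some $s$. By induction on $l$ and the observation, $M/J^sM$ is null. Hence $M/I_LM$ is null, which proves the Claim.

Finally, let $J$ be the product of all $I_L$ with $\dim L<m$. By the Claim, $M/JM$ is null. But $J$ is spanned by words whose weights span a space of dimension at least $m$. By Theorem 3.1, it annihilates $H_{m-1}(\Delta)\supset M$. Thus $M$ is null.

Over a field, $H_m(\mathcal D)$ is null directly by Proposition 4.2. The Claim then needs only $\Delta'=EU$, and hence only $n$-tameness. The final step is unchanged. ∎

## 6. Necessity in Theorem 2.2

### Integral coefficients

Call a system *negligible* if some positive integer multiple of it is null. Systems modulo negligible ones form a $\mathbb Q$-linear abelian category.

Let $\mathcal O$ be the ring generated by all complex roots of unity. It is a free abelian group. We need a uniform variant of the Lennox–Robinson boundedness theorem used in [Lo].

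**Lemma 6.1.** *Let $K$ be nilpotent of class at most $c$, acting on an $\mathcal O$-module $B$ through a character $\psi$. For every $g\in K$, a power of $\psi(g)-1$ depending only on $i$ and $c$ annihilates $H_i(K;B)$.*

*Proof.* If $K$ is abelian, then $g$ acts on homology both trivially and as $\psi(g)$. Otherwise let $Z$ be the last nontrivial term of the lower central series. It is central and lies in $\ker\psi$. So $K/Z$ acts on each $H_b(Z;B)$ through $\psi$. Apply induction and the Lyndon–Hochschild–Serre spectral sequence. ∎

Suppose that $H_i(\bar C)$ is null for $i\le n$, but $(*_n)$ fails. By Carathéodory's theorem there are $\lambda\in W_j$ and linearly independent $\alpha_1,\dots,\alpha_k\in W_1$ with
$$-\lambda=\sum t_i\alpha_i,\qquad t_i>0,\qquad m:=j+k\le n.$$
We allow $k=0$.

Choose nonzero Lie homomorphisms $f_i:\mathfrak u\to\mathbb Q_{p_i}$ supported on $\mathfrak u_{p_i,\alpha_i}$. Let $\chi_p:\mathbb Q_p\to\mathcal O^\times$ have kernel $\mathbb Z_p$, and put $\psi(\exp x)=\prod_i\chi_{p_i}(f_i(x))$. This character of $U$ is trivial on $K_q^r$ exactly when $q$ lies in a polyhedron
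$$\Pi_r=\{q:\alpha_i(q)\le c_{i,r}\text{ for }1\le i\le k\}.$$
These polyhedra decrease with $r$. Take $P=U$ in §4, so that $\mathcal C'$ is a complex of constant sheaves. Restriction makes
$$Y_r=H_m(\mathcal D_{\Pi_r})$$
a direct system.

*The system $Y$ is negligible.* If $k=0$, then $Y=H_m(\bar C_U)$, which is null by Lemma 2.1. Let $k\ge1$.

On any subgroup where $\psi$ is nontrivial, it takes a value $\zeta$ of prime order $p\in S$, and $\zeta-1$ divides $p$. By Lemma 6.1, an integer depending only on $i$ and $U$ kills $H_i(U;\mathcal O_\psi)$. The same integer kills $H_i(K^r_q;\mathcal O_\psi)$ whenever $q\notin\Pi_r$.

Now $H_m(\bar C\otimes_U\mathcal O_\psi)$ is null by Lemma 2.1. The first bound shows that $H_{m-1}(\mathcal C\otimes_U\mathcal O_\psi)$ is negligible. The second shows that it remains negligible after restriction to $\Pi_r$. On $\Pi_r$ the twist disappears:
$$(\mathcal C\otimes_U\mathcal O_\psi)_{\Pi_r}=(\mathcal C_U)_{\Pi_r}\otimes\mathcal O.$$
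So $H_{m-1}((\mathcal C_U)_{\Pi_r})$ is negligible. Constant sheaves on $\Pi_r$ have no compactly supported cohomology, so $H_*((\mathcal C'_U)_{\Pi_r})=0$. Hence $Y_r\cong H_{m-1}((\mathcal C_U)_{\Pi_r})$, as required.

*The system $Y$ is not negligible.* Choose a prime $\ell\notin S$, and choose $v\in e\mathbb Z^d$ separating the weights of $H_*(\mathfrak u)$. Let $\theta$ act on $\mathfrak u_{p,\alpha}$ by $\ell^{\alpha(v)}$. This automorphism preserves every $K^r_q$. It therefore acts on the spectral sequence
$$E^2_{ab}=H_a((\mathcal H_b)_{\Pi_r})\Longrightarrow H_{a+b}(\mathcal D_{\Pi_r}).$$
It preserves the filtration of Proposition 4.2, and acts on the factor $\mathcal A_r(\mu)$ by $\ell^{\mu(v)}$.

Modulo negligible systems, the spectral sequence splits into generalized eigenspaces of $\theta$. Only the factors $\mathcal A_r(\lambda)$ contribute to the eigenvalue $\ell^{\lambda(v)}$. By Lemma 2.3(b), that summand is concentrated in the column $a=k$, so it survives to $E^\infty$.

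Its term in position $(k,j)$ is an iterated extension of one or more systems $H_k(\mathcal A_r(\lambda)_{\Pi_r})$. By Lemma 2.3(c), each is a system of quasicyclic groups with surjective transition maps. Such a system is not negligible. So $Y$ is not negligible, a contradiction.

### Field coefficients

Use coefficients in a field throughout. Suppose that $H_i(\bar C)$ is null for $i\le n$, but $\mathfrak u$ is not $n$-tame. Choose a minimal positively dependent set $\alpha_0,\dots,\alpha_k\in W_1$ with $k<n$. Its span $L$ has dimension $k$. Homomorphisms $f_i$ as above give a quotient $\bar U=U/P=\prod_{i=0}^k\mathbb Q_{p_i}$.

Put $\bar C'=C(EU)/C(\Delta')$. By Lemma 2.1, (5) and Proposition 4.2, $H_i(\bar C'_P)$ is null for $i\le n$. The group $P$ acts trivially on $H_*(\Delta')=H_*(\mathcal M(\bar U))$. Induction using Lemma 2.1 now shows that $H_i(\bar C')$ is null for $i\le n$. In particular $\tilde H_k(\Delta')$ is null.

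Take $x_i$ in the $i$-th factor of $\bar U$. The section $\prod_i(x_i-1)$ of $\mathcal M_r(\bar U)$ has support
$$\{q:\alpha_i(q)\le\log_{p_i}\|x_i\|_r\text{ for all }i\}.$$
This set is compact modulo $L^\perp$. So the section defines an element of
$$H^0_c(E/L^\perp;\mathcal M_r(\bar U))=H_k(\Delta'_r),$$
compatibly with $r$, and of augmentation zero if $k=0$. For any prescribed $r'$, it is nonzero at stage $r'$ when the $x_i$ are large enough. This contradicts nullity and completes the proof of Theorem 2.2. ∎

## 7. Proofs of Theorems A and B

### A cocompact model

Suppose that a group $H$ acts on $\mathfrak u$ by graded automorphisms. Let $h\mapsto\bar h$ be a homomorphism onto a finite-index subgroup of $\mathbb Z^d$, whose kernel acts through a relatively compact group. Suppose that all eigenvalues of $h$ on $\mathfrak u_{p,\alpha}$ have absolute value $p^{\alpha(\bar h)}$.

Then $\sup_hp^{-\alpha(\bar h)}\|hx\|$ is finite. Indeed, $H$ is the product of the kernel and $d$ cyclic subgroups, and on a cyclic subgroup boundedness follows from the Jordan form. Using this supremum as the initial norm in (2), we get $hK^r_qh^{-1}=K^r_{q+\bar h}$.

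Define $\hat K^r_q$ like $K^r_q$, but with closed balls. Give $U$ the discrete topology and put
$$X_r=(U\times E)/\sim,\qquad (g,q)\sim(g',q)\iff g^{-1}g'\in\hat K_q^r.$$
This is a locally finite polyhedral complex. The group $U\rtimes H$ acts on it cocompactly by
$$(u,h)[g,q]=[u\,hgh^{-1},\,q+\bar h].$$

The copies of $E$ indexed by $g\in U$ cover $X_r$, and their finite intersections are convex or empty. Their nerve lies between $\Delta_r$ and $\Delta_{r+1}$. By the nerve theorem, we may replace $(\Delta_r)$ by $(X_r)$ in all statements about null homology or homotopy systems. The mapping telescope of $(X_r)$ is contractible, and it is filtered by cocompact finite telescopes.

We apply Brown's criterion [Br] to this telescope. For a discrete group acting with stabilizers of type $F_\infty$, it says:

- The group is $FP_n$ over a ring exactly when the systems $\tilde H_i(X_r)$ over that ring are null for $i<n$.
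- If the group is finitely generated, it is finitely presented exactly when $(\pi_1X_r)$ is null.

The homological criterion also holds for totally disconnected groups acting with compact open stabilizers [CC, Theorem 4.7].

We also use [CT, Theorem E and §1.4]. It says that $U\rtimes\mathbb Z^d$ is compactly presented if $0\notin W_1\cup W_2$ and no two elements of $W_1$ are negatively proportional. These hypotheses are exactly $(*_2)$.

**Lemma 7.1.** *If $(*_2)$ holds, then $(\pi_1X_r)$ is null.*

*Proof.* By Theorem 2.2, $X_r$ is connected for large $r$. The group $U\rtimes e\mathbb Z^d$ defined by the dilations $\delta_v$ acts on it properly and cocompactly, and is compactly presented by [CT]. Hence $\pi_1X_r$ is normally generated by finitely many orbits of loops. These all die at some finite stage of the telescope. ∎

### Proof of Theorem B

By [Ti], the $S$-arithmetic group is $FP_n$ if and only if $\mathbf G(F_v)$ has the compactness property $CP_n$ of [AT] for every finite $v\in S$. It is finitely presented if and only if all these groups are compactly presented [Kn].

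Both properties are unchanged on passing to a closed cocompact subgroup [AT]. By [BT, §9], one such subgroup is $G=\mathbf U_v(F_v)\rtimes\mathbb Z^d$, where $\mathbb Z^d$ is the cocharacter lattice of $\mathbf T_v$ evaluated at a uniformizer.

Let $K\le G$ be compact open. Property $CP_n$ says that the Rips complexes of $G/K$ have null reduced homology below degree $n$. Apply Brown's criterion to those complexes and to our telescope. By Theorem 2.2, $CP_n$ is equivalent to $(*_n)$. For $n\ge2$, this condition also gives compact presentability by [CT]. ∎

### Proof of Theorem A

It suffices to treat $\Gamma/R$ as in (1). We make a finite-index subgroup act cocompactly on the spaces $X_r$, with finitely generated nilpotent stabilizers. The theorem then follows from Brown's criterion, Theorem 2.2 and Lemma 7.1. The use of a locally compact completion follows [KL].

*Completion.* Since $N$ is minimax, $\log N$ lies in a finitely generated $\mathbb Z[1/S]$-module for some finite set of primes $S$. Thus $\mathfrak d_p(N)=0$ for $p\notin S$. Moreover, any subgroup of $N$ that is relatively compact in $\prod_{p\in S}\exp\mathfrak n_p$ is finitely generated.

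For $M\le N$, some nonzero integer multiple of the additive span of $\log M$ lies in $\log M$ [Se, Ch. 6]. Every $\mathbb Z_p$-submodule of $\mathfrak n_p$ is the sum of a subspace and a finitely generated module. Hence $U(M)=\prod_p\exp\mathfrak d_p(M)$ is a cocompact normal subgroup of the closure $\overline M$. We have $U=U(N)/U(R)$.

*A nilpotent supplement.* This is a near-splitting argument as in [LR]. Choose a finitely generated $B\le\Gamma$ with $NB$ of finite index, such that $M=B\cap N$ has least Hirsch length.

Suppose that $B$ does not act unipotently on $M_{\rm ab}\otimes\mathbb Q$. Then this module has a nontrivial simple quotient $V$. Since $B/M$ is abelian, $H^2(B/M;V)=0$. So the map $M\to V$ extends to a derivation $f:B\to V$.

The induced derivation $B/M\to V/f(M)$ takes values in a finitely generated submodule. That submodule has finite exponent and finite rank, so it is finite. Hence the subgroup $f^{-1}(0)$ has finite-index image in $B/M$. It meets $N$ in a group of smaller Hirsch length, so a suitable finitely generated subgroup of it contradicts minimality.

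Thus the action is unipotent and $B$ is nilpotent. Replace $\Gamma$ by $NB$.

*The grading.* Since $B$ is nilpotent, $\mathfrak n_p\otimes\overline{\mathbb Q}_p$ is the sum of its generalized $B$-eigenspaces. Grouping them by absolute value gives a $B$-invariant grading of $\mathfrak n_p$. It induces a grading of $\mathfrak u_p$ with the sets $W_j$ defined in §1.

Write $\mathfrak n_0=\bigoplus_p\mathfrak n_{p,0}$. The finitely generated group $B\cap N$ lies in $\exp\mathfrak n_0$. For $M=N$ or $M=R$, the group $B$ preserves a lattice in $\mathbb Q_p\log M/\mathfrak d_p(M)$, so this quotient has weight zero. Therefore
$$\overline M=U(M)\,(\overline M\cap\exp\mathfrak n_0).$$

Intersect $\overline N\cap\exp\mathfrak n_0$ with the groups $K^r_0$ of $B$-equivariant gauges on $\bigoplus_p\mathfrak n_p$. This exhausts it by $B$-invariant compact open subgroups. By cocompactness of $U(N)$ and $U(R)$, a sufficiently large one, $T$, satisfies
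$$B\cap N\subset T,\qquad\overline N=U(N)T,\qquad\overline R=U(R)(T\cap\overline R).$$

*The action.* Form the group $\overline NB\supset\Gamma$ from $\overline N\rtimes B$ by identifying the two copies of $B\cap N$. Put $H=TB$. Then $H/T=\mathbb Z^d$, and $H$ preserves the grading. So $U\rtimes H$ acts on the spaces $X_r$.

For large $r$, the image of $T\cap U(N)$ in $U$ lies in every $K_q^r$, because it is compact and of weight zero. The action therefore descends to $\overline NB/U(R)$. The normal subgroup $\overline R$ fixes the copy $[1,E]$ pointwise. It then fixes all translates of that copy, so it acts trivially.

The group $\overline N$ is transitive on the fibres of $X_r\to E$, with open stabilizers. Its dense subgroup $N$ is transitive too. Hence $\Gamma/R$ acts cocompactly.

A stabilizer in $\overline N$ is compact modulo $\overline R$. So it equals $K\overline R=KR$ for some compact open $K\le\overline N$. Its intersection with $N$ is $(K\cap N)R$, and $K\cap N$ is finitely generated. Thus the stabilizers in $\Gamma/R$ are finitely generated nilpotent. ∎

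## 8. Consequences

Recall that a finitely generated module $D$ over an abelian group $Q$ is *$n$-tame* if there is no relation $\chi_1+\dots+\chi_n=0$ among nonzero real characters such that $D$ is not finitely generated over any of the monoids $\{\chi_i\ge0\}$.

**Corollary 8.1.** *Let $\Gamma$ be finitely generated of finite rank, with $N\lhd\Gamma$ nilpotent and $Q=\Gamma/N$ abelian. If $D=\bigoplus_i\gamma_iN/\gamma_{i+1}N$ is finitely generated and $n$-tame over $Q$, then $\Gamma$ is of type $F_n$.*

*Proof.* The module $D$ is Noetherian of finite rank, so its torsion subgroup is finite. We may therefore assume that $N$ and $Q$ are torsion-free. Also, each $\gamma_iN$ has finite index in its isolator. Filter the additive span of $\log N$ by the subspaces $\gamma_i\mathfrak n$. The associated graded group is then commensurable with $D$.

If $\alpha$ is a weight of $\mathfrak u_p$, it follows that $D$ has unbounded projection to the $\alpha$-part of $D\otimes\mathbb Q_p$. The monoid $\{\alpha\le0\}$ acts boundedly on that part, so $D$ is not finitely generated over it. In particular $\alpha\ne0$. By tameness, no $n$ weights of $\mathfrak u$ have a nontrivial nonnegative relation. Each element of $W_j$ is a sum of $j$ weights of $\mathfrak u$, so $(*_n)$ holds. ∎

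This proves the tameness conjecture of [KMN, §5] for groups of finite rank. Together with [KMN, Theorem 5.4], it gives their conjectured bound for centralizers. Namely, if $\Gamma$ is $FP_n$ of finite rank, $\Gamma'$ is nilpotent of class $c$, and a group of order $s$ acts on $\Gamma$, then the fixed subgroup is $FP_{\lfloor n/sc\rfloor}$.

**Corollary 8.2.** *Let $\mathbf B=\mathbf U\rtimes\mathbf T$ be a Borel subgroup of any Chevalley group, and let $\mathbf U(\mathbb Z[1/m])\le\Gamma\le\mathbf B(\mathbb Z[1/m])$. Consider the characters $v_p\circ\beta$, where $p\mid m$ and $\beta$ is a simple root. Then $\Gamma$ is of type $F_n$ if and only if no nontrivial nonnegative combination of at most $n$ of them vanishes on $\Gamma$.*

*Proof.* Here $\mathfrak u_p=\operatorname{Lie}\mathbf U(\mathbb Q_p)$ for $p\mid m$. By Kostant's theorem [Ko], the torus weights of $H_j(\mathfrak u_p)$ are $\rho-w\rho$, with $w$ of length $j$. Each is a positive combination of at most $j$ simple roots. So $(*_n)$ is equivalent to $n$-tameness, which is the stated condition. ∎

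This removes the restrictions on the primes and on the root system in the finiteness theorem of [Sc].

**Example 8.3.** Let $m\ge4$ and
$$N=\big(UT_m(\mathbb Z[1/p])/\text{centre}\big)\times\mathbb Z[1/p].$$
Let $\mathbb Z^{m-1}$ act diagonally on the first factor, so that the simple roots $\alpha_i$ form a basis of $E^*$. Put $\eta=\sum\alpha_i$. Let it act on the second factor with weight $-t\eta$, where $t$ is a large integer.

The only positive relation in $W_1$ involves all $m$ of its elements. For large $t$, no $W_j$ contains $0$. However, the deleted centre gives $\eta\in W_2$, and $-\eta$ is a positive multiple of an element of $W_1$. So $N\rtimes\mathbb Z^{m-1}$ is finitely presented and is $FP_{m-1}$ over every field, but it is not $FP_3$ over $\mathbb Z$.
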